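\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\title{The Approximation Ratio of Sum-of-Squares Relaxations of Forms on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dotp}[1]{\langle #1\rangle}
\newcommand{\Opt}{\textup{\textsc{Opt}}}
\newcommand{\SOS}{\textup{\textsc{OptSOS}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ex}{ex}
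\DeclareMathOperator{\sz}{sz}
\DeclareMathOperator{\vect}{vec}

\begin{document}

\begin{abstract}
We determine how well a constant level of the Sum-of-Squares hierarchy
approximates the maximum absolute value of an arbitrary form of degree $d$ on
the unit sphere in $n$ variables. For every $\eps>0$, some level depending only
on $d$ and $\eps$ has approximation ratio $O(n^{(d-2)/4+\eps})$. The best
polynomial-time guarantee in the literature is $n^{(d-2)/2}$ up to logarithmic
factors. Our exponent matches the known lower bound for random forms, so random
forms are the worst case for the hierarchy, up to $n^{\eps}$. In particular,
the spectral norm of a $3$-tensor can be estimated in polynomial time within
$n^{1/4+\eps}$, and the best separable state value within $n^{1/2+\eps}$. The
main step is a structure theorem for pseudo-distributions: whenever two
independent samples can have a large inner product, a single fixed subspace
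accounts for it.
\end{abstract}

\maketitle

\section{Introduction}
The maximum of a form on the unit sphere is an eigenvalue when the form is
quadratic, and is NP-hard to compute from degree three onwards. The usual way
to bound it is the Sum-of-Squares hierarchy (\cite{Las}, \cite{Par}), whose
$k$-th level is a semidefinite program (SDP) of size $n^{O(k)}$. Yuan and
Parrilo \cite{YP} showed that a small SDP approximates the geometric mean of
positive semidefinite (PSD) quadratic forms within a constant factor. They
compared this with the guarantee for general forms, which loses a factor of
about $n$ for every two degrees. It has remained open whether that loss is real
or comes from the analysis.

In this paper we answer this question for forms of any fixed degree. The true
loss of the hierarchy is the square root of the known bound.

\begin{definition}\label{def:sos}
A \emph{pseudoexpectation of level $k$} is a linear functional $\pE$ on real
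polynomials of degree at most $2k$ such that $\pE 1=1$ and $\pE f^2\ge0$
whenever $\deg f\le k$. It is \emph{on the sphere} if
$\pE[(\norm{x}^2-1)f]=0$ whenever $\deg f\le 2k-2$. For a real form $p$ of
degree $d\le 2k$ in $n$ variables, let
\begin{align*}
\Opt(p)=\max_{\norm{x}=1}|p(x)|,\qquad
\SOS_k(p)=\max_{\pE}\,|\pE\, p|,
\end{align*}
where $\pE$ ranges over the pseudoexpectations of level $k$ on the sphere.
\end{definition}

For fixed $k$, the value $\SOS_k(p)$ is the larger of two SDP values and can be
computed to any desired precision in polynomial time. Our main result bounds
its distance from the true optimum.

\begin{theorem}\label{thm:main}
For every $d\ge3$ and $\eps>0$ there are constants $k$ and $C$ such that, for
every $n$ and every real form $p$ of degree $d$ in $n$ variables,
\begin{align*}
\Opt(p)\le\SOS_k(p)\le C\,n^{(d-2)/4+\eps}\,\Opt(p).
\end{align*}
\end{theorem}

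Random forms are known to have a gap of $n^{(d-2)/4-\eps}$ at every constant
level, so the exponent cannot be lowered (Section \ref{sec:tight}).

The proof is organized around the inner product $\dotp{u,u'}$ of two
independent samples from a pseudo-distribution, which we call their
\emph{overlap}. Suppose $u$ is a unit vector in a subspace of dimension $m$ and
its overlap is about $m^{-1/2}$, as for a uniformly random vector. Then a
Cauchy--Schwarz argument shows that using $u$ in one slot of a tensor gains
only a factor $m^{1/4}$ over the true optimum. The difficulty is that the
overlap may be much larger, though only on a rare event, as it is for sparse
vectors. We prove that every such excess is explained by a fixed subspace on
which $u$ can have unusually large weight (Theorem \ref{thm:overlap}).
Projecting onto the best subspace removes the excess and costs at most the
remaining factor $(n/m)^{1/4}$. Doing this in $d-2$ slots gives Theorem
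\ref{thm:main}.

The theorem has two limitations. The level $k$ comes from a compactness
argument, and we do not estimate it. The theorem bounds the value of the
relaxation, and does not give a rounding algorithm that finds a point on the
sphere.

\subsection{Related Work}
For products of PSD quadratic forms, the constant in \cite{YP} was shown to be
optimal unless $\mathrm{P}=\mathrm{NP}$ by Ebrahimnejad, Nagda and Oveis Gharan
\cite{ENO}. Anari and Ebrahimnejad \cite{AE} then settled the related problem
of approximating permanents of PSD matrices.

For general forms, He, Li and Zhang \cite{HLZ} obtained the ratio
$O(n^{(d-2)/2})$ in polynomial time, and So \cite{So} improved it to
$O((n/\log n)^{(d-2)/2})$. The convergence results of \cite{DW} and \cite{FF}
apply at levels that grow with $n$. The closest earlier work is by Bhattiprolu,
Ghosh, Guruswami, Lee and Tulsiani \cite{BGGLT}, who obtained the ratio
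$O((n/q)^{(d-2)/2})$ in time $n^{O(q)}$. They reached the exponent $(d-2)/4$
for forms with nonnegative coefficients. The same exponent is known for random
forms \cite{BGL}. Ghosh \cite{Gho} recently proved that a linear programming
hierarchy has gap $n^{d/2-O(1)}$, so Theorem \ref{thm:main} separates it from
Sum-of-Squares for large $d$.

Several recent papers treat special quartic forms. Hopkins and Tiegel \cite{HT}
gave a polynomial improvement for the $2\to q$ norm, and asked for an extension
to the best separable state problem. For measurements of bounded norm, that
problem can be solved to constant additive error in time
$\exp(\widetilde O(\sqrt n))$ (\cite{BKS}, \cite{JWX}, \cite{AHR}). These
results do not improve the polynomial-time multiplicative ratio $n$ for it.

Our proof uses three ideas from other areas:
\begin{enumerate}
\item Working at a scale where the moments of the overlap stop growing is
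modeled on additive smoothing, as used by Bateman and Katz \cite{BK}.
\item Repeatedly gluing a tensor to its mirror image is the iterated
Cauchy--Schwarz method from the theory of graph norms \cite{CL}.
\item We need a product rule for PSD forms (Proposition \ref{prop:product}).
Such rules fail for the spectral norm of a general tensor \cite{HW}, and weak
versions were studied in \cite{Mon} and \cite{LW}. The proof we give combines
Lieb's reflection argument \cite{Lie} with the symmetric subspace method
\cite{CKR}. We include it in full as a tool and claim no priority for it.
\end{enumerate}

\subsection{Contributions}
The new results of this paper are the following.
\begin{enumerate}
\item The bound $n^{(d-2)/4+\eps}$ on the ratio of constant-level
Sum-of-Squares for all forms (Theorem \ref{thm:main}). With the known lower
bound, this determines the worst-case exponent (Corollary \ref{cor:exponent}).
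\item An exact formula for the exponent of the overlap of a pseudo-distribution
in terms of its weight on subspaces (Theorem \ref{thm:overlap}).
\item Polynomial-time estimates for tensor norms and for the best separable
state value, with half of the previous exponents (Section \ref{sec:apps}).
\end{enumerate}

\subsection{Notations}
We write $\norm{\cdot}$ for the Euclidean norm of a vector and the operator
norm of a matrix, and $\norm{\cdot}_F$ for the Frobenius norm. The L\"owner
order is $\preceq$, and all projectors are orthogonal. The factors of
$(\R^n)^{\otimes N}$ are called \emph{sites}. An operator on some of the sites
is extended by the identity to the others, and $\Tr_Z$ is the partial trace
over a set $Z$ of sites. A tensor $T$ of order $d$ is identified with a
$d$-linear form, and its spectral norm $\norm{T}$ is the maximum of
$|T(x_1,\dots,x_d)|$ over unit vectors. If $T$ is symmetric and
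$p(x)=T(x,\dots,x)$, then $\norm{T}=\Opt(p)$ by Banach's theorem \cite{Ban}.

\section{Motivation and Applications}\label{sec:apps}
Each of the following problems is a special case of computing $\Opt(p)$.
Throughout this section $d$ and $\eps>0$ are fixed.

\subsection{Spectral Norm of Tensors}
A tensor $T\in(\R^n)^{\otimes d}$ defines a form $T(x_1,\dots,x_d)$ on
$\R^{dn}$, whose optimum is $d^{-d/2}\norm{T}$ by the AM/GM inequality. A
complex tensor has the same spectral norm as the real part of its multilinear
form on $\R^{2n}$. Theorem \ref{thm:main} therefore gives the following.

\begin{corollary}
The spectral norm of a real or complex $n\times\dots\times n$ tensor of order
$d$ can be estimated in deterministic polynomial time within a factor
$O(n^{(d-2)/4+\eps})$.
\end{corollary}

\subsection{Best Separable State}
For $M\succeq0$ on $\C^n\otimes\C^n$, let $h(M)$ be the maximum of
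$\dotp{x\otimes y,M(x\otimes y)}$ over unit vectors $x,y$. This quantity
governs proof systems with two unentangled provers \cite{HM}. The largest
eigenvalue of $M$ approximates it within a factor $n$ (see \cite{AHR}). The
objective is a quartic form on $\R^{4n}$ with optimum $h(M)/4$, so we obtain a
polynomial improvement of the kind asked for in \cite{HT}.

\begin{corollary}
For every $M\succeq0$, the value $h(M)$ can be estimated in deterministic
polynomial time within a factor $O(n^{1/2+\eps})$.
\end{corollary}

\subsection{Products of Nonnegative Forms}
Let $p$ be a nonnegative form of fixed degree $2r$, for instance a product of
nonnegative forms of any degrees. The objective in \cite{YP} is normalized as
$p^{1/r}$, and the general guarantee quoted there is $\Omega(1/n)$. Theorem
\ref{thm:main} with $\eps=1/2$ gives
$\SOS_k(p)^{1/r}=O(\sqrt n)\,\Opt(p)^{1/r}$, which improves this guarantee to
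$\Omega(1/\sqrt n)$.

\section{Sum-of-Squares Relaxation}\label{sec:sos}
This section sets up the language of the proof and states the structure
theorem.

\subsection{Background on Pseudoexpectations}
A \emph{polynomial vector} is a vector whose entries are polynomials. The
following facts hold whenever the degrees involved are small enough for the
level.

\begin{fact}\label{fact:basic}
Let $\pE$ be a pseudoexpectation.
\begin{enumerate}
\item[(a)] $(\pE\dotp{u,v})^2\le\pE\norm{u}^2\cdot\pE\norm{v}^2$ for polynomial
vectors $u,v$.
\item[(b)] If $g$ and $f-g$ are sums of squares, then $\pE g^q\le\pE f^q$ for
integers $q\ge1$.
\item[(c)] The functional $\pE\otimes\pE$, on two independent copies of the
variables, is a pseudoexpectation of the same level.
\end{enumerate}
\end{fact}
\begin{proof}
The bilinear form $\pE\dotp{u,v}$ is PSD, which gives (a). For (b), the
polynomial $f^q-g^q=(f-g)\sum_i f^ig^{q-1-i}$ is a sum of squares. For (c), the
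moment matrix of $\pE\otimes\pE$ is a principal submatrix of the Kronecker
square of the moment matrix of $\pE$.
\end{proof}

\subsection{Exponents}\label{sec:exponents}
Theorem \ref{thm:main} concerns only powers of $n$, so we pass to a limit in
which constants and logarithms disappear. Fix integers $n=n_\nu\to\infty$,
pseudoexpectations $\pE=\pE_\nu$ whose levels tend to infinity, and a
nonprincipal ultrafilter $\mathcal U$ on the indices $\nu$. For a sequence of
numbers $a=a_\nu\ge0$, define its \emph{exponent}
\begin{align*}
\ex(a)=\lim_{\nu\to\mathcal U}\frac{\log a_\nu}{\log n_\nu}\in[-\infty,\infty].
\end{align*}
From now on polynomials, matrices, subspaces and ranks are sequences indexed by
$\nu$, and we suppress the index. Degrees, numbers of sites and exponents do
not depend on $\nu$. Every fixed expression in $\pE$ is then defined for all
large $\nu$.

Exponents add under products, and constants and powers of $\log n$ have
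exponent $0$. A sum of $(\log n)^{O(1)}$ nonnegative terms has the exponent of
its largest term, where the largest term is chosen separately for each $\nu$.
A choice among a bounded number of options is constant on a set in
$\mathcal U$, so we may treat it as fixed.

\begin{definition}
The \emph{size} of a polynomial $f$ is
\begin{align*}
\sz(f)=\sup_{q\in\{2,4,8,\dots\}}\frac1q\ex(\pE f^q).
\end{align*}
The size of a polynomial vector $u$ is $\sz(u)=\frac12\sz(\norm{u}^2)$. A
matrix of polynomials is regarded as the vector of its entries.
\end{definition}

For true distributions, $n^{\sz(f)}$ is the largest value that $|f|$ takes with
probability $n^{-O(1)}$. Size behaves like the logarithm of a supremum norm.

\begin{fact}\label{fact:size}
For polynomials $f,g$, polynomial vectors $u,v$ and a polynomial matrix $B$,
none of size $+\infty$:
\begin{enumerate}
\item[(a)] $\ex|\pE f|\le\sz(f)$, $\;\sz(f^2)=2\sz(f)$ and
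$\sz(fg)\le\sz(f)+\sz(g)$.
\item[(b)] If $\norm{u}^2-\norm{v}^2$ is a sum of squares, then
$\sz(v)\le\sz(u)$.
\item[(c)] $\sz(\dotp{u,v})\le\sz(u)+\sz(v)$ and $\sz(Bu)\le\sz(B)+\sz(u)$.
\end{enumerate}
\end{fact}
\begin{proof}
By Fact \ref{fact:basic}(a), $|\pE f|^{1}\le(\pE f^2)^{1/2}\le(\pE
f^4)^{1/4}\le\cdots$ and $(\pE f^qg^q)^2\le\pE f^{2q}\,\pE g^{2q}$. This gives
(a). Part (b) follows from Fact \ref{fact:basic}(b). Part (c) follows from (a)
and (b), since $\norm{u}^2\norm{v}^2-\dotp{u,v}^2$ is a sum of squares.
\end{proof}

\subsection{Overlap and Weight on Subspaces}
For a polynomial vector $u$ with values in $\R^n$, let
$\rho_N=\pE\,(uu^T)^{\otimes N}$, a PSD matrix on $N$ sites. If $u'$ is an
independent copy of $u$, then
$\norm{\rho_N}_F^2=(\pE\otimes\pE)\dotp{u,u'}^{2N}$.

\begin{definition}
Let
\begin{align*}
\omega(u)=\sup_{N\ge1}\frac1N\ex\norm{\rho_N}_F,\qquad
\kappa(u)=\sup_{Q}\Big(\sz(Qu)-\frac14\ex(\rank Q)\Big),
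\end{align*}
where $Q$ ranges over nonzero projectors on $\R^n$. The entries of $Q$ are
numbers and do not depend on the variables.
\end{definition}

The size of the overlap $\dotp{u,u'}$ under $\pE\otimes\pE$ is at most
$\omega(u)$. Also, $Q=I$ and Fact \ref{fact:size}(b) give
\begin{align}\label{eq:kappa-range}
\sz(u)-\tfrac14\le\kappa(u)\le\sz(u).
\end{align}

\begin{theorem}\label{thm:overlap}
If $u$ is a polynomial vector with values in $\R^n$ and $\sz(u)=0$, then
$\omega(u)=2\kappa(u)$.
\end{theorem}

\begin{example}
If $u$ is uniform on the sphere, then $\omega(u)=-1/2$, and the supremum
defining $\kappa(u)$ is attained at $Q=I$. Now let $u$ have $s=n^{\alpha}$
entries $\pm s^{-1/2}$ in random positions, with $\alpha<1/2$. Two samples are
usually orthogonal, but their overlap is $\pm1/s$ with probability about
$s^2/n$. Here $\omega(u)=-\alpha$, and the supremum is attained by the
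projector onto one coordinate.
\end{example}

We prove Theorem \ref{thm:overlap} in Section \ref{sec:overlap}, after deducing
Theorem \ref{thm:main} from it.

\section{Analysis of the Relaxation}\label{sec:analysis}
We first show that any polynomial vector correlates with one whose overlap is
that of a random vector in some subspace. We then bound a tensor on vectors of
this kind.

\subsection{Reducing the Overlap}
\begin{lemma}\label{lem:slot}
Let $z$ be a polynomial vector of finite size with values in $\R^n$, and let
$\tau>0$. There are a subspace $V\subseteq\R^n$, with $\mu=\ex(\dim V)$, and a
polynomial vector $u$ of size $0$ with values in $V$, such that
\begin{align*}
\sz(\dotp{u,z})\ge\sz(z)-\frac{1-\mu}{4}-\tau,\qquad
\omega(u)\le-\frac{\mu}{2}+2\tau.
\end{align*}
\end{lemma}
\begin{proof}
Choose a projector $P$ with $\sz(Pz)-\mu/4\ge\kappa(z)-\tau$, where
$\mu=\ex(\rank P)$. Let $V$ be its range and put $u=n^{-\sz(Pz)}Pz$. Then
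$\sz(u)=0$ and $\dotp{u,z}=n^{-\sz(Pz)}\norm{Pz}^2$, so
$\sz(\dotp{u,z})=\sz(Pz)$. The first claim follows from \eqref{eq:kappa-range}.

Given a nonzero projector $Q$, choose a nonzero projector $Q'\preceq P$ with
$PQP\preceq Q'$ and $\rank Q'\le\rank Q$. Since $Q'u=n^{-\sz(Pz)}Q'z$,
\begin{align*}
\sz(Qu)-\tfrac14\ex(\rank Q)
\le\sz(Q'z)-\tfrac14\ex(\rank Q')-\sz(Pz)
\le\kappa(z)-\sz(Pz)\le-\frac\mu4+\tau.
\end{align*}
Thus $\kappa(u)\le-\mu/4+\tau$, and Theorem \ref{thm:overlap} gives the second
claim.
\end{proof}

\subsection{Bounding a Tensor by Overlaps}
\begin{lemma}\label{lem:frob}
Let $T\in(\R^n)^{\otimes d}$ with $\norm{T}=1$, and let $u_1,\dots,u_d$ be
polynomial vectors of size $0$. For $a\le d-2$, suppose that $u_a$ takes values
in a subspace $V_a$ with $\ex(\dim V_a)=\mu_a$. Then
\begin{align*}
\sz\big(T(u_1,\dots,u_d)\big)\le\frac12\sum_{a=1}^{d-2}\big(\mu_a+\omega(u_a)\big).
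\end{align*}
\end{lemma}
\begin{proof}
Let $B$ be the $n\times n$ polynomial matrix
$T(u_1,\dots,u_{d-2},\cdot,\cdot)$. For any polynomial matrix $A$, Fact
\ref{fact:size} gives
$2\sz(Au_d)=\sz(\dotp{u_d,A^TAu_d})\le\sz(A^TAu_d)$. Applying this repeatedly,
we find that for every power of two $q$,
\begin{align}\label{eq:power}
\sz\big(T(u_1,\dots,u_d)\big)\le\sz(Bu_d)\le\frac1{2q}\sz\big((B^TB)^qu_d\big)
\le\frac1{4q}\sz(f),\qquad f=\Tr\big[(B^TB)^{2q}\big].
\end{align}
Write $f=\dotp{F,\bigotimes_{a\le d-2}u_a^{\otimes4q}}$ with
$F\in\bigotimes_aV_a^{\otimes4q}$. In orthonormal bases of the $V_a$, each
entry of $F$ is the trace of a product of $n\times n$ matrices of norm at most
$\norm{T}=1$. Hence $\ex\norm{F}_F\le1+2q\sum_a\mu_a$.

For every $N$, Fact \ref{fact:size}(a) applied to $\pE\otimes\pE$ gives
\begin{align*}
\ex\Big\lVert\pE\bigotimes_{a\le d-2}u_a^{\otimes N}\Big\rVert_F^2
=\ex\Big((\pE\otimes\pE)\prod_{a\le d-2}\dotp{u_a,u_a'}^N\Big)
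\le N\sum_{a\le d-2}\omega(u_a).
\end{align*}
For each $r$ we have
$\pE f^r\le\norm{F}_F^r\,\norm{\pE\bigotimes_au_a^{\otimes4qr}}_F$. Therefore
$\sz(f)\le1+2q\sum_a(\mu_a+\omega(u_a))$. Substitute this in \eqref{eq:power}
and let $q\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Evaluation at a point of the sphere is a pseudoexpectation, which gives the
first inequality. Suppose that no $k$ and $C$ satisfy the second. Then for each
$\nu\ge d$ there are a form $p$ in $n=n_\nu$ variables with $\Opt(p)=1$ and a
pseudoexpectation of level $\nu$ on the sphere with
\begin{align*}
|\pE\,p|>\nu\,n^{(d-2)/4+\eps}.
\end{align*}
Let $T$ be the symmetric tensor of $p$, so that $\norm{T}=1$. Since
$|\pE\,p|\le\norm{T}_F\le n^{d/2}$, we have $n_\nu\to\infty$, and we are in the
setting of Section \ref{sec:exponents}. The vector of variables $x$ has size
$0$, and $\sz(p)\ge(d-2)/4+\eps$.

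Fix $\tau>0$ and start from $u_1=\dots=u_d=x$. For $a=1,\dots,d-2$ in turn, let
\begin{align*}
z=T(u_1,\dots,u_{a-1},\,\cdot\,,u_{a+1},\dots,u_d).
\end{align*}
By Fact \ref{fact:size}, $\sz(T(u_1,\dots,u_d))\le\sz(z)\le d/2$, so $z$ has
finite size. Replace $u_a$ by the vector that Lemma \ref{lem:slot} gives for
$z$, and let $\mu_a$ be the corresponding exponent. This lowers
$\sz(T(u_1,\dots,u_d))$ by at most $(1-\mu_a)/4+\tau$ and does not change the
other vectors. After the last step, Lemma \ref{lem:frob} applies and yields
\begin{align*}
\sz(p)-\sum_{a=1}^{d-2}\Big(\frac{1-\mu_a}4+\tau\Big)
\le\sz\big(T(u_1,\dots,u_d)\big)
\le\sum_{a=1}^{d-2}\Big(\frac{\mu_a}4+\tau\Big).
\end{align*}
The $\mu_a$ cancel, leaving $\sz(p)\le(d-2)/4+2(d-2)\tau$. This is a
contradiction when $\tau$ is small.\qed

\section{Overlaps of Pseudo-Distributions}\label{sec:overlap}
We now prove Theorem \ref{thm:overlap}. Throughout, $u$ has size $0$, and we
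abbreviate $\omega=\omega(u)$ and $\kappa=\kappa(u)$. Note that
$\ex(\Tr\rho_N)\le0$ for all $N$.

The idea is to start from a projector on $j$ sites that nearly attains
$\omega$, and to glue it repeatedly to its mirror image. The copies of a given
site form a column. If all columns could be compressed into small subspaces,
a product rule would give a subspace of $\R^n$ that beats $\kappa$. So some
column cannot be compressed, and gluing along it produces a better operator.
Enough such steps contradict the choice of the starting projector.

\subsection{Background on Product Forms}
For a PSD matrix $H$ on $W_1\otimes\dots\otimes W_r$, define
\begin{align*}
\beta(H)=\max\big\{\Tr[H(X_1\otimes\dots\otimes X_r)]\;:\;
X_a\succeq0\text{ Hermitian on }W_a,\ \norm{X_a}_F\le1\big\}.
\end{align*}
This function is monotone and subadditive in $H$. We regard $H\otimes H$ as a
matrix on $\bigotimes_a(W_a\otimes W_a)$, again with $r$ factors. The following
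product rule is proved in Appendix \ref{sec:product}.

\begin{proposition}\label{prop:product}
$\beta(H\otimes H)\le\beta(H)^2$ for every $H\succeq0$.
\end{proposition}

We also need to compare $\beta$ with $\kappa$.

\begin{lemma}\label{lem:beta-kappa}
With one factor for each site, $\ex\beta(\rho_N)\le2N\kappa$.
\end{lemma}
\begin{proof}
We have $\beta(\rho_N)=\pE\prod_au^TX_au$ for some admissible $X_a$. Taking
real parts does not change $u^TX_au$, so we may assume that each $X_a$ is real.
Its $i$-th largest eigenvalue is at most $i^{-1/2}$. Thus
$X_a\preceq\sum_l2^{-l/2}Q_{a,l}$, a sum of $O(\log n)$ terms with projectors
$Q_{a,l}$ of rank at most $2^l$. Expand the product and keep the largest term.
For some nonzero projectors $Q_a$, Fact \ref{fact:size}(a) then gives
\begin{align*}
\ex\beta(\rho_N)\le\sum_{a=1}^N\Big(2\sz(Q_au)-\frac12\ex(\rank Q_a)\Big)\le2N\kappa.
\end{align*}
\end{proof}

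\subsection{Gluing}
An \emph{array} is a set of sites with some disjoint subsets of equal size,
called \emph{columns}. The sites in no column are called \emph{spent}. For a
PSD matrix $H$ on an array, we compute $\beta(H)$ by tracing out the spent
sites and using one factor for each column. For a real square matrix $G$ on an
array, put
\begin{align*}
b(G)=\max\{\beta(GG^T),\ \beta(G^TG)\}.
\end{align*}
If $P$ is a tensor product of projectors on columns, then $b(PG)\le b(G)$.
Indeed, $G^TPG\preceq G^TG$, and compressing an admissible $X_a$ by a projector
keeps it admissible.

\begin{lemma}\label{lem:glue}
Let $G$ be a matrix with $\norm{G}\le1$ on an array with $N$ sites and $r\ge2$
columns of size $t$. Let $Q$ be a projector on a column $Z$ with $QG=G$, and
let $\sigma$ be the partial trace of $GG^T$ over all sites outside $Z$. Then
there is a matrix $G'$ with $\norm{G'}\le1$, on an array with $2N-t$ sites and
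$r-1$ columns of size $2t$, such that
\begin{enumerate}
\item[(a)] $(\Tr\rho_NG)^2\le\Tr(\rho_tQ)\cdot\Tr(\rho_{2N-t}G')$,
\item[(b)] $\norm{G'}_F^2=\Tr\sigma^2$,
\item[(c)] $b(G')\le4n^{2t}\,b(G)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S$ be the set of sites outside $Z$, and let $S_1,S_2$ be two copies of it.
The new array is $Z\cup S_1\cup S_2$. Its columns are the unions of the two
copies of each old column other than $Z$. Let $G_1$ and $G_2$ be $G$ acting on
$Z\cup S_1$ and on $Z\cup S_2$, and set $G'=G_1^TG_2$. Clearly
$\norm{G'}\le1$.

Let $y$ be the polynomial vector on $Z$ obtained by contracting
$Gu^{\otimes N}$ with $u$ at every site of $S$. Then $Qy=y$ and
\begin{align*}
\dotp{u^{\otimes N},Gu^{\otimes N}}=\dotp{Qu^{\otimes t},y},\qquad
\dotp{u^{\otimes(2N-t)},G'u^{\otimes(2N-t)}}=\norm{y}^2.
\end{align*}
Part (a) now follows from Fact \ref{fact:basic}(a). For (b), we have
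$\norm{G'}_F^2=\Tr[G_1G_1^TG_2G_2^T]=\Tr\sigma^2$.

For (c), every PSD matrix $A$ on $Z\cup S$ satisfies
$A\preceq n^t\,I_Z\otimes\Tr_ZA$. For rank one this is Cauchy--Schwarz in the
Schmidt basis, and the general case follows by linearity. Taking $A=GG^T$ gives
\begin{align*}
G'G'^T=G_1^T(G_2G_2^T)G_1\preceq n^t\,(G^TG)_{Z\cup S_1}\otimes(\Tr_ZGG^T)_{S_2}.
\end{align*}
The same bound holds for $G'^TG'$ with $S_1$ and $S_2$ exchanged. Let $H$ be
the partial trace of $GG^T+G^TG$ over $Z$ and the old spent sites. Then
$b(G')\le n^t\beta(H\otimes H)\le n^t\beta(H)^2$ by Proposition
\ref{prop:product}. Finally, $\norm{I_Z}_F=n^{t/2}$ gives
$\beta(H)\le2n^{t/2}b(G)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:overlap}}
For any projector $Q$ we have
$\pE\norm{Qu}^{2q}=\Tr(\rho_qQ^{\otimes q})\le\norm{\rho_q}_F(\rank Q)^{q/2}$,
so $2\kappa\le\omega$. Suppose that the inequality is strict. Fix
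$\lambda\in(0,1/8]$ with $\omega\ge2\kappa+10\lambda$, and put
\begin{align*}
\delta=\lambda^4/8,\qquad\varphi(s)=s/2-\lambda s^2.
\end{align*}
The function $\varphi$ is increasing on $[0,1]$. Its strict concavity is what
will make gluing gain.

\medskip\noindent\textbf{Step 1: a nearly extremal projector.}
Let $c$ be the least constant such that, for every $N$ and every nonzero
projector $\Pi$ on $N$ sites,
\begin{align}\label{eq:profile}
\frac1N\ex(\Tr\rho_N\Pi)\le c+\varphi\Big(\frac1N\ex(\rank\Pi)\Big).
\end{align}
Then $c\le0$. Let $\ell_1\ge\ell_2\ge\cdots$ be the eigenvalues of $\rho_N$.
The projector $\Pi$ onto the first $R$ eigenvectors has
$\Tr\rho_N\Pi\ge R\ell_R$. Since $\varphi(s)\le s/2$, inequality
\eqref{eq:profile} gives $\ex(\sqrt R\,\ell_R)\le Nc$ for every choice of $R$.
Now $\norm{\rho_N}_F^2=\sum_R(\sqrt R\,\ell_R)^2/R$ and
$\sum_R1/R=O(\log n)$, so $\omega\le c$. With \eqref{eq:kappa-range} this gives
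\begin{align}\label{eq:c}
c\ge2\kappa+10\lambda\ge-\tfrac12.
\end{align}

Choose a projector $\Pi_0$ on $j$ sites for which \eqref{eq:profile} is tight
to within $\delta$. By Fact \ref{fact:basic}(a), $\Pi_0\otimes\Pi_0$ has the
same property, so we may assume that $j\ge2/\lambda$. Let $\ell_R$ now denote
the eigenvalues of $\rho_j$, and choose $D\le\rank\Pi_0$ to maximize $D\ell_D$.
Then
\begin{align*}
\Tr\rho_j\Pi_0\le\sum_{R\le\rank\Pi_0}\ell_R\le O(\log n)\,D\ell_D.
\end{align*}
Let $G_0$ be the projector onto the first $D$ eigenvectors of $\rho_j$, and put
\begin{align*}
\eta=\frac1j\ex(D),\qquad w=\frac1j\ex(D\ell_D).
\end{align*}
Since $\varphi$ is increasing,
\begin{align}\label{eq:w}
w\ge c+\varphi(\eta)-\delta.
\end{align}
We regard each of the $j$ sites as a column. From $G_0\preceq\rho_j/\ell_D$ and
Lemma \ref{lem:beta-kappa} we get
\begin{align}\label{eq:b0}
\ex b(G_0)\le j(2\kappa-w+\eta).
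\end{align}

\medskip\noindent\textbf{Step 2: a bound for all contractions.}
Let $\theta=\varphi'(\eta)\in[1/4,1/2]$ and $c_1=c+\lambda\eta^2\ge-1/2$. For
all $s$,
\begin{align}\label{eq:tangent}
c+\varphi(s)=c_1+\theta s-\lambda(s-\eta)^2.
\end{align}
We claim that every matrix $G$ on $N$ sites with $\norm{G}\le1$ satisfies
\begin{align}\label{eq:contraction}
\ex|\Tr\rho_NG|\le Nc_1+\theta\ex\norm{G}_F^2.
\end{align}
Let $s_R$ be the singular values of $G$ and $\ell_R$ the eigenvalues of
$\rho_N$, both in decreasing order. Since $s_R\le1$ and $2\theta\le1$, we have
$s_R\le s_R^{2\theta}\le(\norm{G}_F^2/R)^\theta$. By von Neumann's trace
inequality,
\begin{align*}
|\Tr\rho_NG|\le\sum_R\ell_Rs_R\le\norm{G}_F^{2\theta}\sum_R\frac{R^{1-\theta}\ell_R}{R}.
\end{align*}
By \eqref{eq:profile} and \eqref{eq:tangent},
$\ex(R^{1-\theta}\ell_R)\le Nc_1$ for every choice of $R$. This proves
\eqref{eq:contraction}.

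\medskip\noindent\textbf{Step 3: repeated gluing.}
Let $J=\lfloor\lambda j\rfloor$, so that $J\ge\lambda j/2$. For $i=0,\dots,J$
we construct a matrix $G_i$ with $\norm{G_i}\le1$. Writing $t=2^i$, it acts on
an array with $N_i=t(j-i/2)$ sites and $j-i$ columns of size $t$. With
\begin{align*}
v_i=\ex|\Tr\rho_{N_i}G_i|,\qquad f_i=\ex\norm{G_i}_F^2,
\end{align*}
it will satisfy
\begin{align}
v_i&\ge tjw,\label{eq:inv1}\\
\ex b(G_i)&\le t\big(j(2\kappa-w+\eta)+i\big),\label{eq:inv2}\\
v_i-\theta f_i-N_ic_1&\ge t\big(i\lambda^3/2-j\delta\big).\label{eq:inv3}
\end{align}
For $i=J$, the right side of \eqref{eq:inv3} is at least $tj\lambda^4/8>0$.
This contradicts \eqref{eq:contraction}, so the construction proves the
theorem.

For $i=0$ we have $v_0\ge jw$ and $f_0=j\eta$. The three conditions follow from
\eqref{eq:w}, \eqref{eq:b0} and \eqref{eq:tangent}.

Suppose that $G=G_i$ has been constructed and $i<J$. For each column $Z$, let
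$\sigma_Z$ be the partial trace of $GG^T$ over the sites outside $Z$. Order its
eigenvectors by decreasing eigenvalue. Put $R_0=\lceil n^{t(\eta+\lambda)}\rceil$,
and let $P_Z$ project onto the first $\min(R_0,n^t)$ eigenvectors. Split the
remaining eigenvectors into $O(\log n)$ groups with indices in $(R,2R]$, where
$R=2^lR_0<n^t$. The projector $Q$ onto such a group satisfies
\begin{align}\label{eq:group}
\rank Q\le R,\qquad\norm{Q\sigma_ZQ}\le\frac{\Tr\sigma_Z}{R}=\frac{\norm{G}_F^2}{R}.
\end{align}
Order the columns, and let $P$ be the product of all the $P_Z$. Then
\begin{align}\label{eq:expand}
G=PG+\sum_Z\ \sum_{Q\text{ on }Z}\ Q\Big(\prod_{Z'<Z}P_{Z'}\Big)G.
\end{align}

We first show that the term $PG$ is negligible. Since
$\norm{P_Z}_F\le R_0^{1/2}$, we have
$\norm{PG}_F^2=\Tr(GG^TP)\le b(G)R_0^{j/2}$. Using \eqref{eq:inv2} and
$i\le\lambda j$, then \eqref{eq:c}, \eqref{eq:w} and
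$\varphi(\eta)\ge\eta/2-\lambda$, we get
\begin{align*}
\ex\norm{PG}_F^2\le tj\Big(2\kappa-w+\eta+\lambda+\frac{\eta+\lambda}2\Big)\le tj(\eta-7\lambda).
\end{align*}
Also $N_ic_1\le tj(c_1+\lambda/4)$, because $c_1\ge-1/2$. By
\eqref{eq:contraction} and $\theta\ge1/4$,
\begin{align*}
\ex|\Tr\rho_{N_i}PG|\le tj\big(c_1+\theta\eta-\tfrac32\lambda\big)
<tj(c_1+\theta\eta-\delta)\le tjw\le v_i.
\end{align*}

The sum \eqref{eq:expand} has $O(\log n)$ terms, so one of the other terms
$\widehat G$ satisfies $\ex|\Tr\rho_{N_i}\widehat G|\ge v_i$. Let $Z$, $Q$ and
$R$ be its column, projector and group size, and put $\zeta=\ex(R)/t$. Then
$\eta+\lambda\le\zeta\le1$. By \eqref{eq:profile}, \eqref{eq:tangent} and
$\ex(\Tr\rho_t)\le0$,
\begin{align}\label{eq:column}
\ex(\Tr\rho_tQ)\le\min\big\{0,\ t(c_1+\theta\zeta-\lambda^3)\big\}.
\end{align}
Let $G_{i+1}$ be the matrix given by Lemma \ref{lem:glue} for $\widehat G$ and
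$Q$. Its array has $2N_i-t=N_{i+1}$ sites. We check the three conditions.

Lemma \ref{lem:glue}(a) and \eqref{eq:column} give $v_{i+1}\ge2v_i$, which
proves \eqref{eq:inv1}. Lemma \ref{lem:glue}(c) and $b(\widehat G)\le b(G)$
give $\ex b(G_{i+1})\le2\ex b(G)+2t$, which proves \eqref{eq:inv2}.

For \eqref{eq:inv3}, let $\widehat\sigma$ be the partial trace of
$\widehat G\widehat G^T$ over the sites outside $Z$. Projecting other columns
can only decrease this partial trace, so $\widehat\sigma\preceq Q\sigma_ZQ$. By
\eqref{eq:group}, $\Tr\widehat\sigma^2\le\norm{G}_F^4/R$. Parts (a) and (b) of
Lemma \ref{lem:glue} and \eqref{eq:column} now give
\begin{align*}
v_{i+1}\ge2v_i-t(c_1+\theta\zeta-\lambda^3),\qquad f_{i+1}\le2f_i-t\zeta.
\end{align*}
Combining these, the terms in $\zeta$ cancel:
\begin{align*}
v_{i+1}-\theta f_{i+1}-N_{i+1}c_1\ge2(v_i-\theta f_i-N_ic_1)+t\lambda^3.
\end{align*}
This proves \eqref{eq:inv3} for $i+1$ and completes the construction.\qed

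\section{Asymptotically Tight Instances}\label{sec:tight}
The matching lower bound is known, and we quote it without proof.

\begin{theorem}[\cite{HKPRSS}, \cite{PR}]\label{thm:random}
Fix $d\ge3$, $k\ge d$ and $\eps>0$. Let
$p(x)=\sum g_{i_1\dots i_d}x_{i_1}\cdots x_{i_d}$, where the coefficients are
independent standard Gaussians. Then $\SOS_k(p)\ge n^{d/4-\eps}$ with
probability tending to $1$ as $n\to\infty$.
\end{theorem}

A union bound over a net of the sphere shows that these forms have
$\Opt(p)=O(\sqrt n)$ with high probability. Since $\SOS_k$ is nonincreasing in
$k$, Theorems \ref{thm:main} and \ref{thm:random} determine the exponent of the
hierarchy.

\begin{corollary}\label{cor:exponent}
Let $\Gamma_{d,k}(n)$ be the supremum of $\SOS_k(p)/\Opt(p)$ over nonzero forms
of degree $d\ge3$ in $n$ variables. Then
\begin{align*}
\lim_{k\to\infty}\ \limsup_{n\to\infty}\ \frac{\log\Gamma_{d,k}(n)}{\log n}=\frac{d-2}{4}.
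\end{align*}
\end{corollary}

\section{Conclusion}
We have shown that constant levels of the Sum-of-Squares hierarchy approximate
every form on the sphere as well as they approximate a random one, up to a
factor $n^\eps$. The proof reduces an arbitrary pseudo-distribution, one slot
at a time, to one with the overlap of a random vector.

Three questions remain. The first is how large the level must be. Gluing
doubles the degree at each step, so our argument is unlikely to give a small
bound, and a small one would be needed for forms of growing degree such as
those in \cite{YP}. The second is whether a point attaining the ratio can be
found in polynomial time, since the subspace in Lemma \ref{lem:slot} is only
shown to exist. The third is whether an algorithm outside the hierarchy can
beat the exponent $(d-2)/4$. Such an algorithm would also certify bounds on
random tensors that constant-level Sum-of-Squares cannot.

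\appendix

\section{Proof of Proposition \ref{prop:product}}\label{sec:product}
In this appendix all dimensions are fixed and all matrices are complex. We
write $\dotp{A,X}=\Tr(A^\dagger X)$ and $|X|=(X^\dagger X)^{1/2}$. The plan is
to show that $\beta(H^{\otimes m})$ has a maximizer that is symmetric in the
$m$ copies, and then to let $m\to\infty$.

\begin{fact}\label{fact:schwarz}
If $A\succeq0$, then
$|\dotp{A,X}|^2\le\dotp{A,|X|}\,\dotp{A,|X^\dagger|}$ for every $X$. If $A$ is
positive definite and equality holds, then $X$ is a scalar multiple of a PSD
matrix.
\end{fact}
\begin{proof}
Take a singular value decomposition $X=\sum_ls_ly_lz_l^\dagger$ with $s_l>0$.
Then $\dotp{A,X}=\sum_ls_lz_l^\dagger Ay_l$, and the inequality is
Cauchy--Schwarz for this sesquilinear form in $(z_l)$ and $(y_l)$. When $A$ is
positive definite the form is an inner product, so equality forces
$y_l=\gamma z_l$ for a common scalar $\gamma$.
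\end{proof}

Since $|\bigotimes_aX_a|=\bigotimes_a|X_a|$, it follows that $\beta(H)$ is also
the maximum of $|\dotp{H,\bigotimes_aX_a}|$ over arbitrary matrices with
$\norm{X_a}_F=1$. We may assume that $H\ne0$. Fix $m\ge2$, and call a tuple
$(X_1,\dots,X_r)$ of such matrices, with $X_a$ on $W_a^{\otimes m}$, a
\emph{maximizer} if it attains $\beta(H^{\otimes m})$.

A matrix $X$ on $W^{\otimes m}$ has row indices $1,\dots,m$ and column indices
$1',\dots,m'$. We call this the standard \emph{arrangement} of its entries. For
$i\ne j$ we use a second arrangement, in which the rows are indexed by
$(i,i',(l)_{l\ne i,j})$ and the columns by $(j',j,(l')_{l\ne i,j})$.
Rearranging preserves inner products and commutes with the tensor product over
$a$. If $A$ is Hermitian, then $A^{\otimes m}$ becomes
\begin{align}\label{eq:arrange}
\vect(A)\vect(A)^\dagger\otimes A^{\otimes(m-2)}
\end{align}
in the second arrangement. So $H^{\otimes m}$ is PSD in every arrangement. Fix
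an arrangement and a maximizer $(X_a)$, and take absolute values in that
arrangement. By Fact \ref{fact:schwarz}, both $(|X_a|)$ and $(|X_a^\dagger|)$
are again maximizers.

For each $a$, choose finitely many positive definite matrices $A$ that span all
matrices on $W_a$, and let $\Omega_a$ be the sum of their powers
$A^{\otimes m}$. By \eqref{eq:arrange}, $\Omega_a$ is positive definite in
every arrangement. Among all maximizers, choose one that maximizes
\begin{align*}
\Psi(X)=\prod_a|\dotp{\Omega_a,X_a}|.
\end{align*}
This is possible by compactness, and $\Psi(X)>0$ because there is a PSD
maximizer. Multiplying by phases, we may assume that
$\dotp{\Omega_a,X_a}>0$ for all $a$. In every arrangement, Fact
\ref{fact:schwarz} and the choice of $X$ give
\begin{align*}
\Psi(X)^2\le\Psi(|X|)\,\Psi(|X^\dagger|)\le\Psi(X)^2.
\end{align*}
So equality holds in Fact \ref{fact:schwarz} for each $a$. Hence $X_a$ is PSD,
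and in particular Hermitian, in every arrangement.

Being Hermitian in the standard arrangement means that exchanging
$l\leftrightarrow l'$ for all $l$ conjugates the entries of $X_a$. Being
Hermitian in the arrangement for $i,j$ means the same for the exchange
$i\leftrightarrow j'$, $i'\leftrightarrow j$, and $l\leftrightarrow l'$ for
$l\ne i,j$. Composing the two shows that $X_a$ is unchanged when the pair
$(i,i')$ is swapped with $(j,j')$. Thus $X_a$ lies in the $m$-th symmetric
power of the space of matrices on $W_a$.

This symmetric power has dimension $D_a\le(m+1)^{(\dim W_a)^2}$. By Schur's
lemma,
\begin{align*}
X_a=D_a\int\dotp{Y^{\otimes m},X_a}\,Y^{\otimes m}\,dY,
\end{align*}
where $Y$ is uniformly distributed on the matrices with $\norm{Y}_F=1$.
Substituting this for each $a$ gives
$\beta(H^{\otimes m})\le\beta(H)^m\prod_aD_a$.

Finally, tensor powers of a maximizer for $H\otimes H$ show that
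$\beta(H\otimes H)^m\le\beta(H^{\otimes2m})$. Therefore
\begin{align*}
\beta(H\otimes H)^m\le\beta(H)^{2m}\prod_a(2m+1)^{(\dim W_a)^2}.
\end{align*}
Taking $m$-th roots and letting $m\to\infty$ proves the proposition.\qed

\end{document}
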